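# Fourier interpolation at the critical density beyond modular nodes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Fourier interpolation formulas and hyperbolic Fourier expansions at exactly the critical density for a large class of nodes. The class includes all periodic sets with multiplicities, and in particular the radii $\sqrt{kn}$ with multiplicity $k$. The formulas hold in every dimension after a finite-dimensional correction, whose index we compute. They apply when $f$ and $\hat f$ decay faster than $\exp(-K\log^2|x|)$ for every $K$, and this class is sharp. For triple nodes at $\sqrt{3n}$, the theorem extends to Schwartz functions if and only if the dimension is even.

## 1. Introduction

Write $\hat f(\xi)=\int_{\mathbb R^d}f(x)e^{-2\pi ix\cdot\xi}dx$. We regard a radial function as a function of $s=|x|^2$. Thus $f^{(j)}(\lambda)$ is the $j$-th derivative in $s$ at radius $\sqrt\lambda$.

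### Previous results

Hedenmalm and Montes-Rodríguez [HM] proved that the functions $e^{\pi int}$ and $e^{-\pi in/t}$ are weak-star complete in $L^\infty(\mathbb R)$. In [BHMRV] this was upgraded to a series expansion and to an interpolation formula for the Klein–Gordon equation.

Such expansions are dual to Fourier interpolation formulas. Radchenko and Viazovska [RV] recover a radial Schwartz function from the values of $f$ and $\hat f$ at $s=n$; see [BRS] for all $d$. Cohn, Kumar, Miller, Radchenko and Viazovska [CKMRV] do the same with double nodes at $s=2n$, for $d=8,24$. They asked for formulas with higher derivatives (Open Problem 7.1) and with other nodes (Open Problem 7.3).

These proofs use modular forms. For nodes $s=kn$ with $k\ge3$, the relevant group, generated by $\tau+2/k$ and $-1/\tau$, is not discrete. The best results I know for other nodes are the following.

* The nodes $s=n$ can be moved by $\varepsilon(1+n)^{-5/4}$ [RS]. See [RSt] for higher dimensions.
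* In dimension one, gaps in $s$ eventually below a constant less than $1$ give uniqueness and redundant reconstruction formulas. Gaps above a constant greater than $1$ give non-uniqueness [KNS]. See [RR] for the Klein–Gordon analogue and [Ly] for borderline sufficient conditions.
* In dimension two, Hecke triangle groups give formulas with a single higher derivative, for a restricted class of superpositions of Gaussians [Sa].

### New results

A **generating function** is a real entire function with only real zeros, of the form
$$P(s)=\sin\pi(s-\theta)+R(s),\qquad |R(s)|\le \|R\|e^{\pi(1-\delta)|\operatorname{Im}s|},$$
where $\theta\in\mathbb R$, $0<\delta<1$ and $\|R\|=\sup_{\mathbb R}|R|<\infty$.

A **node sequence** is a sequence $\Lambda=(0\le\lambda_0\le\lambda_1\le\cdots)$ which from some point on lists the zeros of a generating function with multiplicity, and whose distinct terms are uniformly separated. Its **offset** is $\lim\frac1n\sum_{j<n}(\lambda_j-j)$, which exists by Lemma 1. Examples are:

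* every sequence with $\lambda_{n+k}=\lambda_n+k$, for which $P=C\prod_{j<k}\sin\frac{\pi(s-\lambda_j)}k$;
* separated zero sets of density one of real-rooted exponential polynomials, such as the aperiodic Fourier quasicrystals of [KS];
* the zeros of $\sin\pi(s-\theta)+R(s)$ for any real $R$ as above with $\|R\|<1/2$, by Rouché's theorem.

Let $\mathcal E$ be the space of continuous radial functions on $\mathbb R^d$ such that
$$|f(x)|+|\hat f(x)|\le C_K\exp(-K\log^2(2+|x|))\quad\text{for every }K.$$
For node sequences $\Lambda,\Lambda'$ put
$$\Sigma f=\big((f^{(j)}(\lambda))_{\lambda\in\Lambda},\ (\hat f^{(j)}(\mu))_{\mu\in\Lambda'}\big),$$
where $j$ always runs below the multiplicity of the node. Let $\mathfrak e$ be the Fréchet space of such families that are $O(e^{-K\log^2\lambda})$ for every $K$.

**Theorem 1.** Let $d\ge1$, and let $\Lambda,\Lambda'$ be node sequences with offsets $\alpha,\beta$.

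(a) The map $\Sigma:\mathcal E\to\mathfrak e$ has closed range and finite-dimensional kernel and cokernel, and
$$\dim\ker\Sigma-\dim\operatorname{coker}\Sigma=\lceil\alpha+\beta-d/4\rceil-1 .$$

(b) If $\Sigma f=0$, then $f$ and $\hat f$ are $O(e^{-c|x|})$.

(c) The map $\Sigma$ becomes injective when the node $0$ is added with sufficiently high multiplicity. It becomes surjective when sufficiently many initial nodes are deleted. It becomes bijective after a suitable change of finitely many nodes. Whenever it is injective, there are $a_{\lambda,j},b_{\mu,j}\in\mathcal E$ such that every $f\in\mathcal E$ satisfies
$$f=\sum f^{(j)}(\lambda)\,a_{\lambda,j}+\sum\hat f^{(j)}(\mu)\,b_{\mu,j},$$
with convergence in $\mathcal E$.

(d) Suppose $\alpha,\beta>0$ and $d/4<\alpha+\beta\le d/4+1$. Let the nodes be the zeros of $\sin\pi(s-\alpha)+R_1$ and $\sin\pi(s-\beta)+R_2$ near $n+\alpha$ and $n+\beta$, $n\ge0$. If $\|R_1\|,\|R_2\|$ are small in terms of $d,\delta,\alpha,\beta$, then $\Sigma$ is bijective.

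In particular, for all $k$ and $d$, a function $f\in\mathcal E$ is recovered from the derivatives of order less than $k$ of $f$ and $\hat f$ at the radii $\sqrt{kn}$, together with finitely many Taylor coefficients at $0$. For the nodes $kn$, $n\ge n_0$, the index is
$$k(2n_0-1)-\lfloor d/4\rfloor .$$
It vanishes for $(k,d,n_0)=(2,8,1)$ and $(2,24,2)$, the two cases of [CKMRV].

The corresponding statement for Schwartz functions is false in general.

**Theorem 2.** In (a) and (b) let $\Lambda=\Lambda'=(3,3,3,6,6,6,\dots)$.

(a) If $d$ is even, Theorem 1(a)–(c) holds for radial Schwartz functions and rapidly decreasing sequences.

(b) If $d$ is odd, no estimate
$$\|f\|_{L^1}\le C\sup_{n\ge1,\ j\le2}n^A\big(|f^{(j)}(3n)|+|\hat f^{(j)}(3n)|\big)\tag{1}$$
holds on any subspace of finite codimension of the radial Schwartz space.

(c) Let $d\geq 1$, $2\sigma\in d/4+\mathbb Z$ and $4\sigma\notin3\mathbb Z$. There is an infinite-dimensional space of radial Schwartz functions with $|f|+|\hat f|\le C\exp(-c\log^2(2+|x|))$ such that $f$ and $\hat f$ vanish to order three at every $s\ge0$ in $\sigma+3\mathbb Z$. If $4\mid d$, the same holds with simple vanishing at the zeros of $\sin\pi s+\varepsilon\cos(\pi s/3)$, for every $0<\varepsilon<1/2$.

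Such a $\sigma$ exists for every $d$, so "every $K$" in the definition of $\mathcal E$ cannot be weakened to "some $K$". For $d=4$, an arbitrarily small periodic perturbation of the nodes $1,2,3,\dots$ can leave $\Sigma$ bijective on $\mathcal E$ while creating an infinite-dimensional kernel in the Schwartz space.

Theorem 1 follows by duality from a theorem on nonharmonic hyperbolic Fourier series. For $w\in\mathbb R$ and $\tau$ in the upper half-plane $\mathbb H$, put
$$(G|S)(\tau)=(\tau/i)^{-w}G(-1/\tau),\qquad h(\tau)=\frac{1+|\tau|^2}{\operatorname{Im}\tau},\qquad W_K(h)=e^{K\log^2h}.$$
Let $Y$ consist of the holomorphic functions on $\mathbb H$ that are $O(W_K(h))$ for some $K$. Let $D(\Lambda)$ consist of the series $\sum c_{\lambda,j}(\pi i\tau)^je^{\pi i\lambda\tau}$ with $c_{\lambda,j}=O(W_K(\lambda+2))$ for some $K$.

**Theorem 3.** The map $L:D(\Lambda)\oplus D(\Lambda')\to Y$, $L(F,G)=F+G|S$, has finite-dimensional kernel and cokernel, and index $1-\lceil\alpha+\beta-w/2\rceil$.

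For $w=0$ and integer nodes, these are the hyperbolic Fourier series of [BHMRV].

I do not determine the smallest finite correction in Theorem 1(c), or the Schwartz case for $k\ge4$. Theorem 2(b) excludes continuous reconstruction but does not decide uniqueness.

**Method.** The function $P$ defines a convolution equation for $F$. The term $R$ involves shorter translations than the sine, and in the weight $W_K$ a shorter translation gains a large power of $h$. This outweighs the polynomial losses of the modular theory, so $R$ acts as a compact perturbation.

## 2. Generating functions and Dirichlet series

Fix $\theta$ and $\delta$. Let $\mathcal P$ be the set of generating functions with these parameters, with the metric $\|P-\tilde P\|$. In Sections 2, 3 and 5 we write $\tau=x+iy$.

**Lemma 1.** Let $P\in\mathcal P$.

(a) We have $|P(s)|\ge c\min\{1,\operatorname{dist}(s,P^{-1}(0))\}^\nu e^{\pi|\operatorname{Im}s|}$, where $c>0$ and $\nu$ depend only on $\delta$ and a bound for $\|R\|$.

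(b) A path in $\mathcal P$ joins $P$ to $\sin\pi(s-\theta)$.

(c) If $P(N)\neq0$, the zeros larger than $N$ have an offset. It is congruent to $\theta$ modulo $1$ and locally constant in $P$.

*Proof.* (a) For $|\operatorname{Im}s|\ge b$ with $b$ large, the sine dominates $R$. For real $x$, Jensen's formula centred at $x+ib$ bounds the number of zeros in $|s-x|<4b$ by some $\nu$. Divide them out. The quotient is zero-free and bounded above in this disc, and bounded below at $x+ib$. By the Borel–Carathéodory inequality, a branch of its logarithm is bounded in $|s-x|\le2b$.

(b) Following Pólya, put
$$P_t(s)=\frac{P(s+it)+P(s-it)}{2\cosh\pi t},\qquad t\geq 0.$$
By Hadamard's factorization, $|P(x+iy)|$ is a strictly increasing function of $|y|$. Hence $P_t$ has only real zeros. Its sine term is unchanged, and its remainder tends to $0$ as $t\to\infty$.

(c) Let $u$ be the branch of $\log(-2ie^{\pi i(s-\theta)}P(s))$ on $\mathbb H$ that vanishes at $i\infty$. It decays exponentially there. By the proof of (a), both $\operatorname{Im}u$ and $\int_0^\infty|u(x+iy)|dy$ are bounded. Cauchy's theorem gives $\int_N^Tu(x)dx=O(1)$.

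Put $\alpha=N+\frac12-\operatorname{Im}u(N)/\pi$, and let $n(x)$ count the zeros in $(N,x]$. Then
$$\operatorname{Im}u(x)=\pi\big(x-n(x)+\tfrac12-\alpha\big).$$
Integration gives $\sum_{j<n}(\lambda_j-j)=\alpha n+O(1)$. Finally, $\alpha$ is continuous in $P$, and $\alpha\equiv\theta$ because $P(N)$ is real. ∎

Apply the Paley–Wiener theorem to $(R(s)-R(0))/s$. We obtain $r\in L^2[-1+\delta,1-\delta]$ with $\|r\|_2\le C\|R\|$ such that the operator
$$R(D)F(\tau)=R(0)F(\tau)+\int r(t)F'(\tau+t)\,dt$$
multiplies $e^{\pi is\tau}$ by $R(s)$. With $p_\pm=\pm e^{\mp\pi i\theta}/2i$, put
$$P(D)F(\tau)=p_+F(\tau+1)+p_-F(\tau-1)+R(D)F(\tau).$$
Set $\eta=\delta/4$, $\Pi=\{|x|<1+\eta,\ y>0\}$ and $\Pi_1=\Pi\cap\{y\le1\}$.

The next lemma is a version of the classical expansion of mean-periodic functions, due to Schwartz and Leont'ev.

**Lemma 2.** Let $N>0$ and $P(N)\ne0$. Let $F$ be holomorphic in $\Pi$, with $P(D)F=0$ for $|x|<\eta$ and $F=O(e^{-\pi Ny})$ as $y\to\infty$. Put $M(v)=\max_{|x|\le1}|F(x+iv)|$.

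Then $F$ extends to $\mathbb H$, and for $0<v\le1$ and $y>v$,
$$|F(\tau)|\le C(1+|x|)^\nu\big(1+(y-v)^{-2}\big)e^{-\pi N_1(y-v)}M(v).\tag{2}$$
Here $N_1>N$ and $C$ are locally uniform in $P$.

As $y\to\infty$, $F$ has an asymptotic expansion $\sum c_{\lambda,j}(\pi i\tau)^je^{\pi i\lambda\tau}$ over the zeros $\lambda>N$, with $c_{\lambda,j}=O_\lambda(M(1))$. If these zeros are separated, the series converges to $F$, and
$$|c_{\lambda,j}|\le C\lambda e^{\pi\lambda v}M(v).\tag{3}$$

*Proof.* For $\operatorname{Re}s<N$ and $|t|\le1$, put
$$\tilde F(s)=\int_{iv}^{i\infty}F(\tau)e^{-\pi is\tau}d\tau,\qquad B(t)=\int_0^tF(iv+t-u)e^{\pi isu}du .$$
Cauchy's theorem gives
$$\int_{iv}^{i\infty}F(\tau+t)e^{-\pi is\tau}d\tau=e^{\pi ist}\tilde F(s)-e^{\pi sv}B(t).$$
Apply $P(D)$ in $t$ at $t=0$. We get $P(s)\tilde F(s)=e^{\pi sv}A(s)$, where $A(s)=(P(D)B)(0)$ is entire. Since $B'=\pi isB+F(iv+t)$,
$$|A(s)|\le CM(v)e^{\pi|\operatorname{Im}s|}\frac{1+|\operatorname{Re}s|}{1+|\operatorname{Im}s|}.$$
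Choose $N_1>N$ with no zeros in $[N,N_1]$. Laplace inversion, Lemma 1(a) and Jordan's lemma give
$$F(\tau)=\frac12\oint\frac{A(s)}{P(s)}e^{\pi is(\tau-iv)}ds$$
for $\tau=iy$, $y>v$. The contour is the boundary of $\{\operatorname{Re}s>N_1,\ |\operatorname{Im}s|<b\}$, for any $b>0$.

The right side is holomorphic for $y>v$, which extends $F$. The choice $b=1/(1+|x|)$ gives (2). Moving $N_1$ to the right and estimating residues on small circles gives the rest. ∎

## 3. Proof of Theorem 3

### Spaces

Define $\gamma\in(0,1]$ by $\gamma\equiv\alpha+\beta-w/2\pmod 1$. A **weight** $W$ is either $W_K$ with $K\ge K_0$, or $W_\infty(h)=e^{\gamma h}$. For $h\ge1$,
$$W(h+1)\le CW(h),\qquad h^AW(h)\le CW(qh).\tag{4}$$
The second inequality holds for given $A$ and $q>1$ once $K_0\ge A/(2\log q)$. We use it for finitely many pairs $(A,q)$, none depending on $K$, and this fixes $K_0$. Each weight extends to a zero-free holomorphic function on $\mathbb C\setminus(-\infty,0]$ with $|W(z)|\le W(|z|)$.

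Let $Y_W$ be the Banach space of holomorphic functions on $\mathbb H$ with norm $\sup y^{w/2}|\psi|/W(h)$. Define $Y_W^-$ in the same way with $W(h)/h$ in place of $W(h)$. The inclusion $Y_W^-\subset Y_W$ is compact by Montel's theorem. Since $h(-1/\tau)=h(\tau)$, the involution $|S$ is an isometry of both spaces.

Put $m=3|w|+3$. Let $X(P,N)$ be the space of functions $F$ as in Lemma 2 with
$$\|F\|=\sup_{\Pi_1}y^m|F|/W(h)<\infty.$$
It is a Banach space by (2). Its elements are small outside $\Pi_1$:
$$y^{w/2}|F(\tau)|\le C\|F\|\,W(h)/h\qquad(\tau\notin\Pi_1).\tag{5}$$
For $y\ge1$ this follows from (2) with $v=1/2$. For $y\le1$ and $|x|\ge1+\eta$, take $v=y/(1+y)$ to get $|F|\le C\|F\|h^{\nu+m+4}W(2/y)$. Then use $h\ge(1+\eta)\cdot2/y$ and (4).

Given generating functions $P,Q$ and numbers $N,N'>0$ with $P(N)Q(N')\ne0$, let
$$Z_W=\{(F,G)\in X(P,N)\times X(Q,N'):F+G|S\in Y_W\},$$
with the graph norm.

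### Arithmetic progressions

The following construction is that of [RV] and [BHMRV], with characters added.

**Lemma 3.** Let $P,Q$ be pure sines whose first zeros beyond $N,N'$ are $\alpha,\beta$. Suppose $\alpha+\beta-w/2=\iota+\gamma$ with an integer $\iota\ge0$. Then $L:Z_W\to Y_W$ is injective. Its range is the common kernel of $\iota$ continuous functionals that are linearly independent on $Y_W^-$.

*Proof.* Let $J=\theta_2^4/\theta_3^4$ be the modular lambda function, and let $\mathcal D=\{\tau\in\mathbb H:|x|\le1,\ |\tau|\ge1\}$. We use these classical facts.

* $J(\tau+2)=J(\tau)$ and $J(-1/\tau)=1-J(\tau)$.
* $J$ maps the interior of $\mathcal Q=\mathcal D\cup(-1/\mathcal D)$ conformally onto $\mathbb C\setminus((-\infty,0]\cup[1,\infty))$.
* $J$ maps $\mathcal D\cup\{i\infty\}$, with its vertical sides glued, onto $\operatorname{Re}\zeta\le\frac12$.

Put $\Omega=\theta_3^{2w}J^\alpha(1-J)^\beta$, positive on the imaginary axis. It is zero-free and satisfies $\Omega(\tau+2)=e^{2\pi i\alpha}\Omega(\tau)$. The operation $|S$ interchanges $\alpha$ and $\beta$. The theta transformation laws give, as $\tau\to\pm1$ in $\mathcal Q$,
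$$h=\tfrac2\pi\log|J|+O(1),\qquad|\Omega|\asymp y^{-w}|J|^{\iota+\gamma}.$$

For $\psi\in Y_W$ of norm at most $1$, define $p$ on the slit plane by $p(J)=\psi/\Omega$. For large $|\zeta|$,
$$|p(\zeta)|\le C|\zeta|^{-\iota-\gamma}\omega(|\zeta|),\qquad\omega(t)=(\log t)^{|w|}W(\tfrac2\pi\log t).$$
For large $t$, $\omega(t)$ increases and $t^{-3\gamma/4}\omega(t)$ decreases. Let $\ell$ be the line $\operatorname{Re}\zeta=\frac12$, oriented upward. Our functionals are the moments $\int_\ell\zeta^jp(\zeta)d\zeta$, $0\le j<\iota$. They are given by linearly independent finite measures on the unit semicircle. By Weierstrass's theorem they are independent on polynomials in $(\tau-i)/(\tau+i)$.

Suppose $\psi=L(F,G)$. Then $F/\Omega$ and $-(G|S)/\Omega$ are holomorphic functions $\Phi_L,\Phi_R$ of $J$ to the left and right of $\ell$. They are $O(|\zeta|^{-\iota-\gamma/4})$, and $\Phi_L-\Phi_R=p$ on $\ell$. Closing contours shows that the moments vanish. If $\psi=0$, Liouville's theorem gives $F=G=0$.

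Conversely, suppose the moments vanish. Define $\Phi_L,\Phi_R$ on the two sides of $\ell$ by
$$\frac1{2\pi i}\int_\ell\frac{p(t)}{t-\zeta}dt=\frac{\zeta^{-\iota}}{2\pi i}\int_\ell\frac{t^\iota p(t)}{t-\zeta}dt .$$
Turn both halves of $\ell$ by $\pi/4$ into the half-plane not containing $\zeta$. Then $|t-\zeta|\asymp|t|+|\zeta|$ for large $\zeta$, so $\Phi_L$ and $\Phi_R$ are $O(|\zeta|^{-\iota-\gamma}\omega(|\zeta|)\log|\zeta|)$.

Define $F,G$ on $\mathcal D+2\mathbb Z$ by $F=\Omega\,\Phi_L(J)$ and $G=-(\Omega|S)\,\Phi_R(1-J)$. They have the required quasi-periodicity and decay at $i\infty$. They continue across the unit semicircle with $F+G|S=\psi$, and
$$y^{w/2}(|F|+|G|)\le Ch^{2|w|+1}W(h)\quad\text{on }\mathcal D.$$

If $F$ and $G$ extend to $y>y_0>0$, then $\psi-G|S$ continues $F$ across the part of the line $y=y_0$ inside the unit disc. The same holds for $G$. By quasi-periodicity and compactness both extend to a larger half-plane. Hence they extend to $\mathbb H$.

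It remains to bound them. Let $|\tau|<1$, and choose $\tau_1\in-1/\tau+2\mathbb Z$ with $|x_1|\le1$. Then $h(\tau_1)\le h(\tau)$ and
$$y^{w/2}|F(\tau)|\le W(h(\tau))+y_1^{w/2}|G(\tau_1)|,$$
and likewise with $F$ and $G$ interchanged. If $|\tau_1|<1$, then $|\operatorname{Re}(1/\tau)|\ge1$. This gives $|\tau|^4\le x^2\le1-y^2$, hence $y_1^{-2}\le y^{-2}-1$. So the iteration reaches $\mathcal D$ in at most $1+y^{-2}$ steps. Therefore $|F|+|G|\le Cy^{-m}W(h)$ on $\Pi_1$. ∎

### Moving the nodes

This is the main step.

**Lemma 4.** Let $P(N)\ne0$. For $\tilde P\in\mathcal P$ close to $P$ there is an isomorphism $T:X(P,N)\to X(\tilde P,N)$ such that $F\mapsto TF-F$ is bounded into $Y_W^-$. Its norm as a map into $Y_W$ tends to $0$ as $\tilde P\to P$.

*Proof.* Put $\Delta=\|\tilde P-P\|\,\|F\|$ and $\phi=\tilde P(D)F=(\tilde R-R)(D)F$. For $|x|\le2\eta$, the value $\phi(\tau)$ involves $F$ and $F'$ only at real parts in $[-1+2\eta,1-2\eta]$. Let $a=1+(1-\eta)^2$. Cauchy's estimate on discs of radius $\eta\min(y^2,1)$, together with (2) and (4), gives for $|x|\le2\eta$
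$$|\phi|\le C\Delta W(a/y)\quad(y\le1),\qquad|\phi|\le C\Delta e^{-\pi N_1y}\quad(y\ge1).$$

*Splitting $\phi$.* Put
$$\kappa(\tau)=e^{\pi iN\tau}W(2+ia/\tau),\qquad\Phi(\tau)=\frac{\kappa(\tau)}{2\pi i}\int_0^{i\infty}\frac{\phi(\zeta)}{\kappa(\zeta)}\frac{d\zeta}{\zeta-\tau}\qquad(x\ne0).$$
The density $\phi/\kappa$ is $O(\Delta e^{-c|\zeta|})$. Let $\Phi_L,\Phi_R$ be the restrictions of $\Phi$ to $x<0$ and $x>0$. Both continue to $\mathbb H$, where $\Phi_L-\Phi_R=\phi$. Directly from the definition,
$$|\Phi(\tau)|\le C\Delta\frac{e^{-\pi Ny}}{1+|y|}\qquad(|x|\ge\eta/2,\ y\in\mathbb R).\tag{6}$$
For $0<|x|\le2\eta$ and $y>0$, both continuations are at most $C\Delta e^{-\pi Ny}W(2+a/y)/|x|$. The functions $|\Phi_L|^{1/2}$ and $|\Phi_R|^{1/2}$ are subharmonic, and $|x|^{-1/2}$ is integrable. Averaging over discs of radius $\eta\min(y^2,1)$ therefore gives
$$|\Phi_L|+|\Phi_R|\le C\Delta(1+y^{-2})e^{-\pi Ny}W(2+a/y)\qquad(|x|\le\eta,\ y>0).\tag{7}$$

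*Solving $\tilde P(D)u=\phi$.* The function
$$u_1(\tau)=\Phi_L(\tau-1)/p_+-\Phi_R(\tau+1)/p_-$$
is holomorphic on $\mathbb H\cup\{|x|<1\}$. We have $\tilde P(D)u_1=\phi+\phi_1$, where
$$\phi_1(\tau)=\frac{p_-}{p_+}\Phi_L(\tau-2)-\frac{p_+}{p_-}\Phi_R(\tau+2)+\tilde R(D)u_1(\tau).$$
By (6), $e^{-\pi iN\tau}\phi_1$ has norm $O(\Delta)$ in the Hardy space $H^2$ of the full vertical strip $|x|<2\eta$. Hence
$$\phi_1(\tau)=\int_{\mathbb R}A(\xi)e^{\pi i(N+i\xi)\tau}d\xi,\qquad\|Ae^{2\pi\eta|\xi|}\|_2\le C\Delta .$$
Define $u_2$ by the same integral with $A(\xi)/\tilde P(N+i\xi)$ in place of $A(\xi)$. By Lemma 1(a), $u_2$ is holomorphic and $O(\Delta e^{-\pi Ny})$ for $|x|<1+\eta$, and $\tilde P(D)u_2=\phi_1$.

Set $TF=F-u_1+u_2$. It satisfies the hypotheses of Lemma 2 for $\tilde P$.

*Estimates.* On the part of $\Pi_1$ with $|x|\le1-\eta/2$, (6) gives $|TF-F|\le C\Delta$. On the rest of $\Pi_1$, (7) gives $|TF-F|\le C\Delta y^{-2}W(a/y)$. There $yh\ge1+(1-\eta/2)^2>a$. So by (4),
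$$|TF-F|\le C\Delta\,h^{-|w|-1}W(h)\quad\text{on }\Pi_1.\tag{8}$$
Thus $T$ maps into $X(\tilde P,N)$. Construct $T'$ in the opposite direction. By (8), $T'T$ and $TT'$ differ from the identity by $O(\|\tilde P-P\|)$, so $T$ is an isomorphism.

By (8) and (5), $TF-F$ is uniformly bounded in $Y_W^-$ for $\|F\|\le1$. By (8), its only possible limit point in $Y_W$ as $\tilde P\to P$ is $0$. Compactness gives the last assertion. ∎

### Conclusion

Let $\alpha,\beta$ be the offsets of the zeros of $P,Q$ beyond $N,N'$. Consider the statement

$(*)$ $L:Z_W\to Y_W$ is Fredholm of index $1-\lceil\alpha+\beta-w/2\rceil$, and $L(Z_W)+Y_W^-=Y_W$.

Adding one node adds one function $\tau^je^{\pi i\lambda\tau}\in Y_W^-$ to the domain. This raises the index by one and lowers an offset by one. So $(*)$ does not depend on $N,N'$, and it is unaffected by finitely many extra nodes in $[0,\infty)$. In this way $Z_W$ is defined for arbitrary node sequences.

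By Lemma 4, $(F,G)\mapsto(TF,G)$ identifies the spaces $Z_W$ for nearby generating functions. It changes $L$ by a bounded map into $Y_W^-$, which is compact as a map into $Y_W$. By Lemma 1(c), the truth of $(*)$ is therefore locally constant in $P$, and likewise in $Q$. It holds for pure sines by Lemma 3. By Lemma 1(b) it always holds. The exponent $\nu$, and hence $K_0$, is uniform along the paths.

Put $z=(\tau-i)/(\tau+i)$ and $e_n=(1-z)^wz^n$. Then
$$y=\frac{1-|z|^2}{|1-z|^2},\qquad h=\frac{2(1+|z|^2)}{1-|z|^2}.$$
So division by $(1-z)^w$ turns $Y_W$ into a space on the disc with a radial weight. Dilation shows that $Y_W^-$ lies in the $Y_W$-closure of $\operatorname{span}\{e_n\}$. Since $L(Z_W)$ is closed of finite codimension, $(*)$ gives $L(Z_W)+\operatorname{span}\{e_n\}=Y_W$.

Consequently, when the weight increases, the kernel of $L$ can only grow and its cokernel can only shrink. The index is constant, so neither changes. Thus there is one finite-dimensional space $V\subset\operatorname{span}\{e_n\}$ with
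$$Y_W=L(Z_W)\oplus V\quad\text{for every weight }W.\tag{9}$$

Finally, $\bigcup_{K<\infty}Y_{W_K}=Y$ and $\bigcup_{K<\infty}Z_{W_K}=D(\Lambda)\oplus D(\Lambda')$. In the second identity, one inclusion follows from (3) with $v=1/\lambda$, and the other from summing the series. Theorem 3 follows. ∎

## 4. Proof of Theorem 1

Let $w=d/2$. The Laguerre functions $\ell_n(s)=e^{-\pi s}L_n^{w-1}(2\pi s)$ form an orthogonal basis of the radial functions in $L^2$, and
$$\hat\ell_n=(-1)^n\ell_n,\qquad\|\ell_n\|_2^2\asymp(n+1)^{w-1},\qquad e^{\pi i\tau s}=\sum e_n(\tau)\ell_n(s).$$
Cauchy's estimate on $|z|=1-1/(n+2)$ and on $|z|=1/2$ gives
$$|\ell_n^{(j)}(s)|\le C_j\min\{(n+1)^{w+j},\,2^ne^{-s}\}.\tag{10}$$
For $f=\sum c_n\ell_n$ put $|f|_K=\sup|c_n|W_K(n+2)$. Splitting the sum at $n=s$ gives
$$|f^{(j)}(s)|+|\hat f^{(j)}(s)|\le C|f|_K/W_{K-1}(s+2).\tag{11}$$

Conversely, let $f\in\mathcal E$. The moments of order $j$ of $|f|$ and $|\hat f|$ are $O_\varepsilon(e^{\varepsilon j^2})$ for every $\varepsilon>0$. Now
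$$\sum c_n\|\ell_n\|_2^2z^n=(1-z)^{-w}\int f(x)e^{\pi i\tau|x|^2}dx.$$
The $j$-th derivative of this function is $O_\varepsilon(e^{\varepsilon j^2})$ on the left half of the disc, since the chain rule costs only $e^{O(j\log j)}$. Replacing $f$ by $\hat f$ gives the right half. Taking $j\approx(\log n)/2\varepsilon$ shows that $|f|_K<\infty$ for all $K$.

So $\mathcal E$ is the Fréchet space defined by the norms $|\cdot|_K$. Evaluation on the Gaussians $e^{\pi i\tau s}$ identifies its dual with $Y$, and the functional $f\mapsto c_n$ with $e_n$. The Fourier transform of $e^{\pi i\tau s}$ is $e^{\pi i\tau s}|S$. Hence the transpose of $\Sigma$ is $L$.

(a) Regard $V$ as a space of functionals. By (9), the map $(\Sigma,V):\mathcal E\to\mathfrak e\oplus V^*$ has a surjective transpose with kernel $\ker L$. By the closed range theorem for Fréchet spaces, it is an isomorphism onto $(\ker L)^\perp\oplus V^*$. So $\dim\ker\Sigma=\dim V$ and $\dim\operatorname{coker}\Sigma=\dim\ker L$.

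(b) If $\Sigma f=0$, pairing with $f$ annihilates the range of $L$. By (9), this functional extends continuously to $Y_{W_\infty}$. Since $|z|\le e^{-1/h}$,
$$|c_n|\le C\|e_n\|_{Y_{W_\infty}}\le Ce^{-c\sqrt n}.$$
Now apply (10).

(c) By (b), $\ker\Sigma$ is a finite-dimensional space of real-analytic functions. So finitely many Taylor coefficients at $0$ separate it.

Since $\ker L$ is finite-dimensional, no nonzero element of it is supported on the nodes beyond a sufficiently large $N$. Deleting the other nodes makes $\Sigma$ surjective. Adding $\dim\ker\Sigma$ suitable point evaluations then makes it bijective.

If $\Sigma$ is injective, it has a continuous left inverse. Apply this inverse to the expansion of $\Sigma f$ in the unit vectors of $\mathfrak e$.

(d) Here Lemma 3 applies with $\iota=0$, so $L$ is invertible for the pure sines. It stays invertible by the last assertion of Lemma 4. ∎

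We also need a quantitative form. Let $|\cdot|_K$ denote the supremum norm on $\mathfrak e$ with weight $W_K(\lambda+2)$. Then
$$|f|_K\le C_K|\Sigma f|_{K+3}\qquad(f\in\mathcal E,\ Vf=0,\ K\ge K_0).\tag{12}$$
To see this, decompose $e_n=L(F,G)+v$ by (9) with $W=W_{K+1}$. We have $\|e_n\|_{Y_W}\le C/W_K(n+2)$. By (3), $F$ and $G$ can be chosen with coefficients $O(W_{K+2}(\lambda+2)/W_K(n+2))$. Pairing with $f$ gives (12).

## 5. Proof of Theorem 2(a)

Call a holomorphic function on $\mathbb H$ *tempered* if it is $O(h^A)$ for some $A$. Write $\equiv$ for equality modulo tempered functions. As in Section 4, the tempered functions form the dual of the radial Schwartz space.

It suffices to show that if $F,G\in D(\Lambda)$ and $F+G|S\equiv0$, then $F\equiv G\equiv0$. Indeed, their coefficients then grow polynomially by (3). The argument of Section 4 then applies to the Schwartz space with the same $V$ and the same $\ker L$.

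Passing to $F\pm G$, we may assume $F+\epsilon F|S\equiv0$ with $\epsilon=\pm1$. Here $w$ is an integer. Put
$$\omega=-\epsilon i^w,\qquad\Phi_t(u)=u^{-w}F(t-1/u),\qquad U\Phi(u)=\omega\Phi(u-1),\qquad E\Phi(u)=\Phi(u/9).$$
The functional equation reads $\Phi_t(u)\equiv\omega t^w\Phi_{-1/t}(t^2u-t)$. Since $\omega^2=(-1)^w$, we obtain
$$\Phi_1\equiv U\Phi_{-1},\qquad\Phi_{\pm1/3}\equiv(-3)^{-w}U^{\pm3}E\Phi_{\mp3},\qquad EU=U^9E.$$

The function $F$ is a quadratic polynomial along each progression $\tau+\frac23\mathbb Z$. Hence, for $t=\frac13$ and $t=3$,
$$\Phi_t-\Phi_{-t}=t(\Phi_1-\Phi_{-1})\equiv t(U-1)\Phi_{-1}.$$
Combining these relations gives
$$\tfrac13(U-1)\Phi_{-1}\equiv(-3)^{-w}\big[(U^3-U^{-3})E\Phi_{-3}-3U^{-3}(U^9-1)E\Phi_{-1}\big].$$
The right side is divisible by $U-1$; this is where even $d$ is used. So there are Laurent polynomials $p_1,p_2$ such that
$$\Xi=\Phi_{-1}-p_1(U)E\Phi_{-3}-p_2(U)E\Phi_{-1}\quad\text{satisfies}\quad(U-1)\Xi\equiv0 .$$

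Tempered functions are the Fourier–Laplace transforms of tempered distributions on $[0,\infty)$. Such distributions can be divided by $\omega e^{-i\xi}-1$, whose zeros are simple and periodic. Hence $\Xi\equiv\Xi_0$ with $U\Xi_0=\Xi_0$. Since $\Xi_0\in Y$ grows subexponentially, its Fourier series shows that it is bounded for $\operatorname{Im}u\ge1$.

Let $M^*(y)=\sup_{v\ge y}M(v)$. Quadratic extrapolation gives $|F(\tau)|\le C(1+|x|)^2M^*(y)$. Because $|\Xi_0|$ is periodic, we may evaluate it with $\operatorname{Re}u$ in a fixed unit interval far from $0$. This gives
$$|\Xi_0(u)|\le C+C(\operatorname{Im}u)^{-A}+CM^*(c\operatorname{Im}u).$$

Let $|x|\le1$ and let $y$ be small. If $\tau=\pm1-1/u$ with $|u|$ larger than a suitable constant, then $\operatorname{Im}u=|u|^2y$, and the definition of $\Xi$ gives
$$|F(\tau)|\le Cy^{-A}+CM^*(8y)+C|u|^wM^*(c|u|^2y).$$
Otherwise $|\tau|\le1-c$, and the functional equation gives
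$$|F(\tau)|\le Cy^{-A}+C|\tau|^{-w-2}M^*(|\tau|^{-2}y).$$
In both cases, for some fixed $q_0>1$,
$$|F(\tau)|\le Cy^{-A}+C\sup_{q\ge q_0}q^{w+1}M^*(qy).$$

For $y_1>0$ let $B=\sup_{y\ge y_1}y^aM^*(y)$, which is finite. For large $a$ we obtain $B\le C_a+Cq_0^{w+1-a}B\le C_a+B/2$, with $C_a$ independent of $y_1$. Hence $F$ is tempered. ∎

## 6. Proof of Theorem 2(b) and (c)

### A closed system of chirps

Put $X=e^{\pi i(s-\sigma)/3}$ and
$$\mathsf P=X^3+bX-\bar bX^{-1}-X^{-3},$$
where $b=-3$ or $b=i\varepsilon$. Then $\mathsf P/2i$ generates the nodes in Theorem 2. Let $\Sigma$ sample at its zeros larger than $1$. The other nodes impose only finitely many conditions.

Reducing $q^6$ modulo $q^3+bq^2-\bar bq-1$, with $q=X^2$, shows that $\mathsf P$ divides
$$\mathsf P_+=X^9-A_0X^{-3}-A_1X^{-1}-A_2X,\qquad A_0=1-2|b|^2-b^3,$$
for suitable $A_1,A_2$. It also divides the conjugate $\mathsf P_-=X^{-9}-\bar A_0X^3-\bar A_1X-\bar A_2X^{-1}$. So for radial Schwartz functions $g_3,g_{-3},g_0$, the function
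$$f=\mathsf P_+g_3+\mathsf P_-g_{-3}+\mathsf Pg_0=\sum_{t\in\{\pm1/3,\pm1,\pm3\}}X^{3t}g_t$$
vanishes at the nodes to the required order. Write $\hat g_t(\xi)=a_t(|\xi|^2)$.

For real $t\ne0$ and $\hat g(\xi)=a(|\xi|^2)$, a Gaussian integral gives
$$\widehat{e^{\pi its}g}=e^{-\pi is/t}g^*,\qquad\widehat{g^*}(\xi)=|t|^we^{\pi i(\frac w2\operatorname{sgn}t-tr)}a(t^2r),\quad r=|\xi|^2.\tag{13}$$
Hence the terms $t$ and $-1/t$ sum to a Fourier eigenfunction with eigenvalue $\epsilon=\pm1$ provided that
$$a_{-1/t}(r)=\epsilon|t|^we^{\pi i(\frac w2\operatorname{sgn}t-tr-\sigma(t+1/t))}a_t(t^2r).\tag{14}$$

Choose $\epsilon$ and $r_*$ with $\epsilon e^{\pi i(w/2-2\sigma-r_*)}=-1$ as follows.

* In case (c), take $r_*=0$. For the perturbed sine, $\sigma=0$.
* In case (b), take $\sigma=0$, $\epsilon=-1$ and $r_*=d/4$.

In both cases $9r_*\equiv r_*\pmod2$. For $r\equiv r_*+\zeta\pmod 2$, equation (14) with $t=1$ says $a_{-1}=-e^{-\pi i\zeta}a_1$. This means
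$$a_0=\frac{A_0a_3+e^{-\pi i\zeta}\bar A_0a_{-3}}{e^{-\pi i\zeta}-1},\tag{15}$$
which we take as the definition of $a_0$. The remaining equations are
$$a_{\mp3}(9r)=\epsilon3^{-w}e^{\pm i\varphi(r)}a_{\pm1/3}(r),\qquad\varphi(r)=\pi\big(\tfrac w2-3r-\tfrac{10}3\sigma\big).$$
For $v=(a_3,a_{-3})^T$ they take the form
$$v(9r)=\zeta^{-1}B(\zeta)v(r),\qquad B(0)=\frac{i\epsilon3^{-w}}\pi\begin{pmatrix}-\bar be^{-i\varphi(r_*)}\\ be^{i\varphi(r_*)}\end{pmatrix}(A_0,\ \bar A_0),\tag{16}$$
with $B$ holomorphic near $0$.

The trace of $B(0)$ is a nonzero multiple of $\operatorname{Im}(b\bar A_0e^{i\varphi(r_*)})$. This is nonzero in each of our cases.

* In (b), $b\bar A_0=-30$ and $\varphi(r_*)=-\pi d/2$, with $d$ odd.
* In (c) with $b=-3$, we have $\varphi(0)\equiv-4\pi\sigma/3\pmod\pi$.
* In (c) with $b=i\varepsilon$, the imaginary part is $\pm\varepsilon(1-2\varepsilon^2)$.

So in a suitable basis $B(0)=\operatorname{diag}(\mu_0,0)$ with $\mu_0\ne0$. The map
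$$p\mapsto\frac{B_{21}+B_{22}p}{B_{11}+B_{12}p}(\zeta/9)$$
is a contraction of the unit ball of $H^\infty$ on a small disc. Its fixed point gives a holomorphic vector $\mathbf u=(1,p)^T$ and a zero-free holomorphic function $\mu$ with
$$B(\zeta)\mathbf u(\zeta)=\mu(\zeta)\mathbf u(9\zeta).$$

Fix a small $\zeta_0>0$. Let $\chi$ be supported in $(\zeta_0,2\zeta_0)$ and of Gevrey class 2, meaning $|\chi^{(j)}|\le C^{j+1}j!^2$. Define $v$ on **level $l$** by
$$v\big(9^{-l}(9^nr_*+\zeta)\big)=\chi(\zeta)\,\mathbf u(9^{-l}\zeta)\prod_{j=1}^l\frac{9^{-j}\zeta}{\mu(9^{-j}\zeta)},$$
and put $v=0$ off these disjoint intervals. In case (c) use all levels $l\ge0$; there $n$ plays no role. In case (b) use $0\le l\le n$, with $n$ large.

Then (16) matches each level $l\ge1$ with level $l-1$. The only unmatched terms are $t=\pm1/3$ on level $0$ and, in case (b), $t=\pm3$ on level $n$. Therefore
$$\hat f-\epsilon f=E_0\ \text{ in case (c)},\qquad\hat f-\epsilon f=E_0+E_n\ \text{ in case (b)},$$
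where $E_l$ comes from level $l$.

Let $\rho=(1+9^nr_*)^{1/2}$. The functions $a_t(|\xi|^2)$ are supported in $|\xi|\le C\rho$. On level $l$ their derivatives of order $j$ are at most $C^{l+j+1}3^{-l^2}j!^2(3^l\rho)^j$. Integrate by parts and use (13). The level-$l$ parts of $f$ and $\hat f$, the error $E_l$, and their first two derivatives are then at most
$$C^{l+1}\rho^C3^{-l^2}\exp\big(-c(|x|/3^l\rho)^{1/2}\big).\tag{17}$$
Since $\mathbf u(0)\notin\ker B(0)$, the pole in (15) is not cancelled. So on level $l$,
$$\max|a_1|\ge C^{-l-1}3^{-l^2}\|\chi\|_\infty.\tag{18}$$
Finally, applying (13) to the slopes $t-1\neq 0$ gives
$$\widehat{X^{-3}f}(\xi)=a_1(|\xi|^2)+H(\xi).\tag{19}$$
Here $H$ is a finite sum of chirps times band-limited functions. It is entire, and $|H|\le C\rho^d$ for $|\operatorname{Re}\xi|\le2\rho$ and $|\operatorname{Im}\xi|\le1/\rho$.

### Proof of (c)

Here $\rho=1$. Each $a_t(|\xi|^2)$ is smooth with compact support, so $f$ is a Schwartz function. Summing (17) gives $|f|+|\hat f|\le C\exp(-c\log^2(2+|x|))$.

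The samples of $f$ vanish, and those of $\hat f$ equal those of $E_0$. By (17), $\Sigma f\in\mathfrak e$. By Theorem 1, for $\chi$ in a subspace of finite codimension there is $f_*\in\mathcal E$ with $\Sigma(f-f_*)=0$. The kernel is therefore infinite-dimensional, provided that $f\notin\mathcal E$ whenever $\chi\ne0$.

Suppose $f\in\mathcal E$. By (19) and the moment bounds of Section 4, the derivatives of order $j$ of $a_1(|\xi|^2)$ are $O(e^{j^2/10})$ in the unit ball. They all vanish at $0$. Level $l$ lies in $|\xi|\le3^{-l}$, so Taylor's formula of order $2l$ gives $|a_1|\le Ce^{2l^2/5}3^{-2l^2}$ there. This contradicts (18) for large $l$. ∎

### Proof of (b)

Here $\rho\asymp3^n$. Suppose that (1) holds on a subspace $\mathcal S_0$ of finite codimension. Fix a space of functions $\chi$ of sufficiently large finite dimension, independent of $n$.

By Theorem 1, for each $n$ we can choose $\chi$ in this space with $\|\chi\|_\infty=1$, together with $f_*\in\mathcal E$, such that
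$$\Sigma f_*=(0,\text{samples of }E_0),\qquad Vf_*=0,\qquad f-f_*\in\mathcal S_0.$$
Indeed, these requirements impose a bounded number of linear conditions on $\chi$.

Then $\Sigma(f-f_*)=(0,\text{samples of }E_n)$. So (1) and (17) give
$$\|f-f_*\|_1\le3^{-n^2+O(n)},\qquad\|f_*\|_1\le3^{O(n)}.$$
Also $|\Sigma f_*|_{K+3}\le CW_{K+4}(9^n)$ by (17). By (12) and (11),
$$|f_*(x)|\le CW_{K+4}(9^n)/W_{K-1}(|x|^2+2).$$
For a fixed large $K$, the integral of $|f_*|$ over $|x|\ge3^{5n/4}$ is thus $O(3^{-n^2})$. Let $f_\flat$ be the restriction of $X^{-3}f_*$ to the complementary ball. By (19),
$$a_1(|\xi|^2)=\hat f_\flat(\xi)-H(\xi)+O\big(3^{-n^2+O(n)}\big).\tag{20}$$

Level $l=\lfloor n/2\rfloor$ is a shell of width $O(3^{-3n/2})$, far from the other levels. Start at a point of this shell where $|a_1|$ is maximal. Take the radial finite difference of (20) of order $8n$, with a step $C3^{-3n/2}$ larger than the width.

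On the left only the first point contributes. By (18), the result has modulus at least $3^{-n^2/4-O(n)}$. The three terms on the right contribute at most
$$3^{O(n)}\big(C3^{-n/4}\big)^{8n},\qquad3^{O(n)}(8n)!\,\big(C3^{-n/2}\big)^{8n},\qquad2^{8n}3^{-n^2+O(n)}.$$
The first bound uses the support of $f_\flat$, and the second is Cauchy's estimate for $H$. Their sum is at most $3^{-n^2+O(n)}$, a contradiction for large $n$. ∎
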